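\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbf{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dbb}{\overline{\partial}_b}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ls}{\lesssim}
\newcommand{\re}{\operatorname{Re}}

\title[The CR vector bundle problem at the critical exponent]{Regularity for the CR vector bundle problem down to the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the local integrability problem for CR vector bundles over strongly pseudoconvex hypersurfaces of class $C^2$ in $\C^n$, $n\ge3$, for connection forms in $L^{2n}$. The frame is continuous, although $2n$ is the critical Sobolev exponent, and no smaller exponent suffices. We also find the optimal H\"older exponent of the frame for connection forms in $L^p$ and in $C^s$. In the latter case the hypersurface need be no smoother than the form.
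\end{abstract}

\maketitle
\tableofcontents

\noindent\textbf{Introduction.}
Let $M$ be a strongly pseudoconvex real hypersurface in $\C^n$. A CR vector bundle over $M$ is described locally by a square matrix $\omega$ of $(0,1)$-forms which is \emph{integrable},
\begin{equation}\label{int}
\dbb\omega=\omega\wedge\omega .
\end{equation}
An invertible matrix of functions $G$ transforms $\omega$ into $\omega^G=(\dbb G+G\omega)G^{-1}$. By a \emph{frame} for $\omega$ we mean a continuous invertible matrix $A$ with $\omega^A=0$, that is,
\begin{equation}\label{frame}
\dbb A=-A\omega .
\end{equation}
Derivatives are taken in the sense of currents. We use the same terms on open subsets of $\C^n$, with $\db$ in place of $\dbb$.

For $n\ge4$, Gong and Webster \cite{GW1} found local frames of class $C^{k+1/2}$ when $\omega\in C^k$ and $M\in C^{k+4}$, where $k\ge1$ is an integer. In \cite{GW2} they reduced the hypothesis on $M$ to $C^{k+5/2}$. They also obtained $C^{1/2}$ frames for continuous $\omega$ and $M\in C^2$, and $C^s$ frames for $\omega\in C^s$ and $M\in C^{s+2}$, with $s>0$ real.

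We shall allow unbounded $\omega$, and remove the extra derivatives on $M$. Let $\Lambda^t$ be the H\"older--Zygmund class. It equals $C^t$ when $t>0$ is not an integer, and we put $\Lambda^\infty=C^\infty$.

\begin{theorem}\label{main}
Let $M\subset\C^n$, $n\ge3$, be a strongly pseudoconvex hypersurface of class $C^l$, $2\le l\le\infty$, and let $\omega$ be integrable. The following hold near each point of $M$.
\begin{itemize}
\item[(a)] If $\omega\in L^{2n}$, there is a continuous frame.
\item[(b)] If $\omega\in L^p$, $2n<p\le\infty$, there is a frame of class $C^{1/2-n/p}$.
\item[(c)] If $\omega\in C^s$, $0<s\le l$, there is a frame which is the restriction to $M$ of a matrix of class $\Lambda^{s+1/2}$ on $\C^n$.
\end{itemize}
\end{theorem}

Here $s$ and $l$ need not be integers, and $s\le l$ is the whole range in which $C^s(M)$ is independent of coordinates. The theorem includes $\dim M=5$, which is excluded in \cite{GW1}, \cite{GW2}. It fails for $n=2$ by Lewy's example. None of the exponents can be improved, even for line bundles.

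\begin{theorem}\label{sharp}
On the Heisenberg group $y_n=|z'|^2$, $n\ge3$, there are $\dbb$-closed scalar $(0,1)$-forms of each of the following kinds.
\begin{itemize}
\item[(a)] $\omega\in L^p$ for all $p<2n$, and there is no continuous frame near $0$.
\item[(b)] $\omega\in L^p$, for a given $p\in[2n,\infty]$, and no frame near $0$ is in $\Lambda^t$ for any $t>1/2-n/p$.
\item[(c)] $\omega\in C^s$, for a given $s\in(0,\infty)$, and no frame near $0$ is in $\Lambda^t$ for any $t>s+1/2$.
\end{itemize}
\end{theorem}

Thus all integrable $L^p$ forms have continuous local frames if and only if $p\ge2n$. The case of equality is not a consequence of Sobolev embedding, since $2n$ is the homogeneous dimension of $M$. Its analogue on $\C^n$ is false, as $\omega=\db\log\log(1/|z|)\in L^{2n}$ shows. On $M$ we have holomorphic peak functions, and they can be used to cancel the unbounded part of a solution.

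Our main tool, constructed in section 2, is a homotopy operator for $\db$ whose kernel is supported in a parabolic cone about the complex tangent plane. In section 3 it yields a formula
\[
\varphi=\dbb P\varphi+P\dbb\varphi+S\varphi
\]
on $M$, with $S$ bounded from $L^1$ to $L^\infty$. Section 4 shows that $P$ maps $L^{2n}$ into the continuous functions, modulo CR functions. With this we transform $\omega$ into a bounded form in section 5. In section 6 the same kernel extends the bundle to the concave side of $M$, by a Picard iteration. There we find a frame by Hartogs' theorem, and estimate it up to $M$, in sections 7 and 8. The examples are in section 9.

We close with some remarks on earlier work. The problem was first solved, for $n\ge4$, by Webster \cite{W}, using Henkin's formula \cite{He}, and the regularity was improved by Ma and Michel \cite{MM}. Gong \cite{G} recently treated the one-sided problem, with bounded or H\"older--Zygmund data, on $C^2$ domains which are strongly pseudoconvex or have three negative Levi eigenvalues. That is the closest result to sections 7 and 8. Passing from $M$ to its sides goes back to Andreotti and Hill \cite{AH}, and section 7 is in the spirit of Siu's extension theorem \cite{Si}. Bounded solutions at a critical exponent were discovered, for Hodge systems, by Bourgain and Brezis \cite{BB}; Wang and Yung \cite{WY} gave versions for $\dbb$ on the Heisenberg group. The principle behind section 4, that an endpoint estimate holds for a class of measures which cannot concentrate to a point mass, is due to Ayoush, Stolyarov and Wojciechowski \cite{ASW} and Stolyarov \cite{St}. Section 5 is an analogue of Uhlenbeck's Coulomb gauge \cite{U}, and section 8 uses Rychkov's one-sided convolutions \cite{R}.

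\section{Initial normalization}

We make a quadratic holomorphic change of coordinates at the given point, and cut off the Taylor remainder of a strictly plurisubharmonic defining function. This allows us to assume that $\omega$ is given near $0$ and that $M=\{\rho=0\}$, where
\begin{equation}\label{rho}
\rho=-y_n+|z|^2+h,\qquad h=o(|z|^2).
\end{equation}
Here $z=(z',x_n+iy_n)$, and $h\in C^l(\C^n)$ has compact support and small $C^2$ norm. So $M$ is compact and strictly convex. Put $D=\{\rho<0\}$, $\Omega=\{\rho>0\}$, and $r_j=2^{-j}$. The signs $\ls$ and $\approx$ denote inequalities up to constant factors.

Write $\rho_z$ for the complex gradient at $z$. On the shell $|\rho|\le1/8$ put
\[
d(\zeta,z)^2=|\rho_\zeta\cdot(\zeta-z)|+|\rho_z\cdot(\zeta-z)| .
\]
By Taylor's formula and strict convexity, $d$ is a quasi-metric and
\[
|\zeta-z|^2+|\rho(\zeta)-\rho(z)|\ls d(\zeta,z)^2\ls|\zeta-z| .
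\]
A $d$-ball of radius $r$ meets each level set of $\rho$ in area $O(r^{2n})$. The balls $B(x,r)$ of $M$ have area $\approx r^{2n}$ for $r\le1$. Hence the fractional integrals
\[
J_kg(x)=\int_M d(x,y)^{k-2n}g(y)\,dS(y),\qquad k=1,2,
\]
have the usual properties. They map $L^p$ to $L^q$ if $p>1$ and $1/q=1/p-k/2n>0$, and they map $L^p$ to $L^\infty$ if $p>2n/k$.

Apart from kernels, all forms are of type $(0,q)$, with scalar or matrix coefficients. A form on $M$ is an expression $\sum\varphi_Jd\bar z^J$ taken modulo $\db\rho$. It is of class $C^s$ if it has a representative with $C^s$ coefficients. Let $\mu=\db1_\Omega=\db\rho\,dS/|d\rho|$. For $\varphi,g\in L^1(M)$, the equation $\dbb\varphi=g$ means that $\db(\mu\wedge\varphi)=-\mu\wedge g$. Where $\rho_{\bar n}\neq0$, this is the usual weak system in the $C^1$ vector fields
\[
X_{\bar j}=\partial_{\bar j}-(\rho_{\bar j}/\rho_{\bar n})\partial_{\bar n},\qquad j<n .
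\]
Suppose that $\varphi,\dbb\varphi\in L^p$, $1\le p<\infty$. By Friedrichs' lemma, $\varphi$ is a limit of $C^1$ forms in the graph norm, and the convergence is also uniform if $\varphi$ is continuous. This justifies the chain rule for a continuous matrix $G$ with $\dbb G\in L^1$. It also justifies the product rule for $G\varphi$ when $\dbb G,\varphi\in L^2$ and $\dbb\varphi\in L^1$. In particular, for such $G$ and $\omega$, with $G$ invertible, $\omega^G$ is integrable wherever $\omega$ is.

On $\Omega$, near $M$, we use the pointwise norm
\[
|f|_*=|\db\rho\wedge f|+\rho^{1/2}|f| .
\]
Splitting off the multiple of $\db\rho$ in each factor, we see that
\begin{equation}\label{prod}
|f\wedge g|\ls|\db\rho\wedge f||g|+|f||\db\rho\wedge g|,\qquad |f\wedge g|_*\ls|f|_*|g|_* .
\end{equation}
Let $f$ and $\db f$ be in $L^1$ up to $M$. We say that $f$ has \emph{trace} $\varphi$ if
\[
\db(1_\Omega f)=1_\Omega\db f+\mu\wedge\varphi .
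\]
Equivalently, $\db\vartheta(\rho/t)\wedge f\to\mu\wedge\varphi$ as $t\to0$, where $\vartheta$ is smooth, $0$ on $(-\infty,1]$, and $1$ on $[2,\infty)$. Call $f$ \emph{tangentially continuous} if $\db\rho\wedge f$ is continuous up to $M$. The two descriptions of the trace give the following facts.
\begin{itemize}
\item[(T1)] If $f$ has trace $\varphi$, then $\db f$ has trace $g$ if and only if $\dbb\varphi=g$.
\item[(T2)] If $f$ is tangentially continuous, its trace is its boundary value. If moreover $g$ has a trace, and $f,g,\db f,\db g$ are bounded in $|\cdot|_*$, then the trace of $f\wedge g$ is the product of the traces.
\end{itemize}
For the last assertion, note that the measures $\db\vartheta(\rho/t)\wedge g$ have bounded mass, so they converge against continuous forms.

\section{Kernels supported in a cone}

Let $\chi$ be smooth, $0\le\chi\le1$, and either identically $1$ or compactly supported. Then $\sqrt\chi$ is Lipschitz. The compactly supported case is needed only in section 6. Put
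\[
\Sigma=\{|\rho|<\epsilon\chi\},\qquad V=\Sigma\cap\Omega,\qquad\tau=\rho/\chi,
\]
\[
a(\zeta)=\rho_\zeta-\tau(\zeta)\chi_\zeta,\qquad N=\chi\,\db\tau=\sum\bar a_j\,d\bar\zeta_j .
\]
If $\chi\equiv1$ we take $\epsilon=1/8$. Otherwise $\epsilon$ is small, depending on $\chi$. Since $|N-\db\rho|\ls\rho^{1/2}$ on $V$, we may use $N$ in place of $\db\rho$ in $|\cdot|_*$.

For $\zeta,z\in\Sigma$ let $w=\zeta-z$, $r=|w|$, and $\Phi=a(\zeta)\cdot w$. The \emph{cone} is the set $\cC=\{(\zeta,z):|\Phi|\le r^2/8\}$. Taylor's formula for the strictly convex function $\rho-\tau(\zeta)\chi$ shows that
\begin{equation}\label{cone}
r^2/4\le\chi(z)\bigl(\tau(z)-\tau(\zeta)\bigr)\le3r^2\quad\text{on }\cC .
\end{equation}
Hence, on $\cC$,
\begin{equation}\label{cone2}
r^2\le8\epsilon\chi(z),\qquad\chi(\zeta)\approx\chi(z),\qquad a(\zeta)-a(z)=O(r).
\end{equation}

Fix $\lambda_0\in C_0^\infty(\{|\xi|<1/8\})$, equal to $1$ near $0\in\C$. With $\lambda=\lambda_0(\Phi/r^2)$, define
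\[
\sigma_0=r^{-2}\sum\bar w_j\,d\zeta_j,\qquad
\sigma=(1-\lambda)\Phi^{-1}\overline{N}(\zeta)+\lambda\sigma_0=\sum\sigma_j\,d\zeta_j .
\]
Then $\sigma$ is $C^1$ off the diagonal, and $\sum\sigma_jw_j=1$. Let $K=c_n\sigma\wedge(\db\sigma)^{n-1}$, where $\db=\db_\zeta+\db_z$, and let $Tf(z)=\pm\int K(\zeta,z)\wedge f(\zeta)$. The constant and the signs are those for which $\sigma_0$ gives the Bochner--Martinelli--Koppelman kernel $K_0$ and operator $\cB$, with $f=\db\cB f+\cB\db f$ for compactly supported $f$.

We estimate $K$ on $\cC$. Let $\Xi$ denote any $1$-form of the type
\[
O(r^{-1})+O(r^{-2})\bigl(N(\zeta)-N(z)\bigr)+O(r^{-1}\chi^{-1/2})N(\zeta).
\]
The forms $\db a_j$ and $\db\bar a_j$ are $O(1)+O(\chi^{-1/2})N$. So by \eqref{cone2}, $\db(\Phi/r^2)$ and $\db(\overline\Phi/r^2)$ are of type $\Xi$. Therefore
\[
\sigma=O(r^{-2})\overline N+O(r^{-1}),\qquad
\db\sigma=r^{-2}\,\Xi\wedge\overline N+r^{-1}\sum\Xi\wedge d\zeta_j .
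\]
Each of $\overline N$, $N(\zeta)-N(z)$ and $N(\zeta)$ occurs at most once in a product. Using $r\ls\chi^{1/2}$, we obtain on $\cC$
\begin{equation}\label{ker}
\begin{aligned}
|K\wedge f|&\ls r^{-2n-1}\bigl(|f|+\chi^{-1/2}|N\wedge f|\bigr),\\
|N(z)\wedge K\wedge f|&\ls r^{-2n-1}\bigl(|N\wedge f|+r|f|\bigr).
\end{aligned}
\end{equation}
The right sides are evaluated at $\zeta$, and the constants do not depend on $\epsilon$.

Next we verify the homotopy formula, working on compact subsets of $\Sigma$. Off $\cC$ we have $|K|\ls|\Phi|^{-n}$, so $|K|\ls(|\Phi|+r^2)^{-n-1/2}$ everywhere. The set $|\Phi|+r^2\le t$ has volume $O(t^{n+1})$ in either variable. Thus $K$ is uniformly integrable in each variable. Off the diagonal, Koppelman's lemma \cite[Ch.~11]{CS} gives $K-K_0=\db K'$, where $K'$ is a linear combination of the forms
\[
\sigma\wedge\sigma_0\wedge(\db\sigma)^k\wedge(\db\sigma_0)^{n-2-k}.
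\]
As above, $|K'|\ls r^{-2n}$ on $\cC$, and $|K'|\ls|\Phi|^{-1}r^{3-2n}$ off $\cC$. So the integral of $|K'|$ over $t\le r\le2t$ is $O(t^2)$. Cutting off at $r\approx t$ and letting $t\to0$, we see that $K-K_0=\db K'$ holds across the diagonal. Hence $\db K=\db K_0$ as currents, and
\begin{equation}\label{homT}
f=\db Tf+T\db f
\end{equation}
for smooth $f$ with compact support in $\Sigma$. The transpose of $T$ takes test forms to continuous forms. So, by regularization, \eqref{homT} holds when $f$ and $\db f$ are compactly supported measures.

Off $\cC$, $\sigma$ is holomorphic in $z$, so $K$ contains no $d\bar z$. Consequently \emph{only the cone contributes to $Tf$ when $\deg f\ge2$.}

\begin{lemma}\label{T}
Let $f$ be a form of degree at least $2$ on $\Sigma$, with measure coefficients, supported in $\{\rho\ge0\}$. Then $Tf$ is defined and vanishes for $\rho<0$. If $\db f$ is also a measure, then \eqref{homT} holds. If $f$ is the extension by zero of a form on $V$, we have the following.
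\begin{itemize}
\item[(i)] If $|f|_*\le\rho^\gamma$, $\gamma>-1/2$, then $Tf$ is continuous on $V$ and $|Tf|_*\le C\rho^{\gamma+1/2}$, with $C$ independent of $\epsilon$.
\item[(ii)] If $|f|\ls\rho^\gamma$, $\gamma>-1$, on compact subsets of $\Sigma$, then $|Tf|\ls\rho^{\gamma+1/2}$ on compact subsets of $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
The points $\zeta$ which contribute to $Tf(z)$ satisfy $0\le\tau(\zeta)\le\tau(z)$ and $\chi(\zeta)\approx\chi(z)$. They stay in a compact subset of $\Sigma$ when $z$ does. The first assertions follow by a cutoff.

Fix $z\in V$, and put $\delta=\rho(z)$ and $t=\chi(z)\tau(\zeta)$. On the cone we have $t\approx\rho(\zeta)$, $|d_\zeta t|\approx1$, and $r^2\approx\delta-t$. A slice $t=\text{const}$ of the cone is a part of a convex hypersurface, and it lies in a box $|w|\ls r$, $|a(z)\cdot w|\ls r^2$. So its area is $O(r^{2n})$. In case (i), since $\rho\le\chi$, \eqref{ker} gives
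\[
|Tf(z)|\ls\int_0^\delta\frac{t^{\gamma-1/2}\,dt}{\sqrt{\delta-t}},\qquad
|N\wedge Tf(z)|\ls\int_0^\delta\Bigl(\frac{t^\gamma}{\sqrt{\delta-t}}+t^{\gamma-1/2}\Bigr)dt .
\]
In case (ii) the first estimate holds with $t^\gamma$ in the numerator. This proves the bounds. Continuity follows from the uniform integrability of $K$.
\end{proof}

Now let $\chi\equiv1$. Let $U$ be the operator obtained in the same way from $-\sum\sigma_j(z,\zeta)\,d\zeta_j$. It satisfies \eqref{homT} for compactly supported forms, and its kernel satisfies \eqref{ker} on the transposed cone. Off that cone the kernel contains no $d\bar\zeta$, so it acts only on forms of degree $n\ge3$. Thus for $\deg f=1,2$, the value $Uf(z)$ involves only points with $\rho(\zeta)-\rho(z)\approx r^2$. By a cutoff near $M$,
\begin{equation}\label{homU}
f=\db Uf+U\db f\quad\text{on }V,\qquad\deg f=0,1,
\end{equation}
provided that $f$ and $\db f$ are locally bounded in $V$ and vanish near $\rho=\epsilon$. For functions the first term is absent.

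Write $U=\sum_{j\ge0}U_j$, by a smooth dyadic partition of unity with $r\approx r_j$ in $U_j$. For $z\in\overline V$ and a large constant $C$, put
\[
\Theta_jf(z)=r_j^{-2n-1}\int_{\zeta\in V,\ d(\zeta,z)\le Cr_j}\bigl(|\db\rho\wedge f|+r_j|f|\bigr).
\]

\begin{lemma}\label{Ulem}
If $\deg f=1,2$, then $|\db\rho\wedge U_jf|\ls\Theta_jf$. If $\deg f=1$ and $d(z,\tilde z)\le r_j$, then
\begin{equation}\label{diff}
|U_jf(z)-U_jf(\tilde z)|\ls\Bigl(\frac{|z-\tilde z|}{r_j}+\frac{d(z,\tilde z)^2}{r_j^2}\Bigr)\Theta_jf(z).
\end{equation}
If $|f|_*\le1$, then $Uf$ is tangentially continuous and $|Uf|_*\ls1$. If in addition $\deg f=1$, then $\|Uf\|_{C^{1/2}(\overline V)}\ls1$.
\end{lemma}

\begin{proof}
The first bound is \eqref{ker}. In degree $1$ the kernel is formed with $\db_\zeta$ alone. Put $\Psi=\rho_z\cdot w$, so that
\[
\db_\zeta\Psi=0,\qquad\db_\zeta\overline\Psi=\overline{\rho_z}\cdot d\bar\zeta=\db\rho(\zeta)+O(r).
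\]
The computation which gave \eqref{ker} now writes the kernel of $U_j$ as
\[
r_j^{-2n-1}\bigl(\db_\zeta\overline\Psi\wedge k'+r_jk''\bigr).
\]
The coefficients of $k'$ and $k''$ are functions of $(\rho_z,\,w/r_j,\,\Psi/r_j^2)$. They are bounded in $C^1$ and supported where the last two arguments are bounded, uniformly in $j$. When $z$ is replaced by $\tilde z$, both $\rho_z$ and $w$ change by $O(|z-\tilde z|)$, and $\Psi$ changes by $O(d(z,\tilde z)^2+r_j|z-\tilde z|)$. This gives \eqref{diff}.

If $|f|_*\le1$, integration over the level sets of $\rho$ gives $\Theta_jf\ls r_j$. Each $U_jf$ is continuous on $\overline V$, so $Uf$ is tangentially continuous. With $\delta=\rho(z)$ we also have $|Uf(z)|\ls\int_\delta^\epsilon(t-\delta)^{-1/2}t^{-1/2}dt\ls\delta^{-1/2}$. Finally, in degree $1$,
\[
|Uf(z)-Uf(\tilde z)|\ls\sum_jr_j\min(1,\,r_j^{-2}|z-\tilde z|)\ls|z-\tilde z|^{1/2}.\qedhere
\]
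\end{proof}

\section{Estimates for a tangential homotopy formula}

We keep $\chi\equiv1$. For $\varphi\in L^1(M)$ of positive degree, put $\E\varphi=T(\mu\wedge\varphi)$. Since $\db\rho\wedge\mu=0$, \eqref{ker} gives
\begin{equation}\label{E}
|\E\varphi(z)|_*\ls\rho(z)^{-n}\int_{d(y,z)^2\le C\rho(z)}|\varphi(y)|\,dS(y).
\end{equation}
If $\dbb\varphi\in L^1$, then \eqref{homT} reads $\mu\wedge\varphi=\db\E\varphi-\E\dbb\varphi$. So $\db\E\varphi=\E\dbb\varphi$ on $V$, and $\E\varphi$ has trace $\varphi$.

Fix $\psi\in C_0^\infty(\Sigma)$, equal to $1$ near $M$. For forms of degree $1$ or $2$ define
\[
P_j\varphi=U_j(\psi\E\varphi)|_M,\qquad P=\sum P_j,
\]
and for $1$-forms define $S\varphi=U(\db\psi\wedge\E\varphi)|_M$. Then $S$ maps $L^1$ boundedly to $L^\infty$. By \eqref{E} and Fubini's theorem, for $x\in M$,
\[
\Theta_j(\psi\E\varphi)(x)\ls r_j^{-2n-1}\int_0^{Cr_j^2}(1+r_jt^{-1/2})\,dt\int_{B(x,Cr_j)}|\varphi|
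\ls r_j^{1-2n}\int_{B(x,Cr_j)}|\varphi| .
\]
By Lemma \ref{Ulem}, $P_j$ therefore has a kernel $k_j(x,y)$ which is supported in $d(x,y)\le Cr_j$ and is $O(r_j^{1-2n})$. In particular
\begin{equation}\label{PJ}
|P\varphi|\ls J_1|\varphi| .
\end{equation}
In degree $1$, \eqref{diff} gives
\begin{equation}\label{lip}
|k_j(x,y)-k_j(\tilde x,y)|\ls r_j^{-2n}d(x,\tilde x).
\end{equation}
It also gives $|P_j\varphi(x)-P_j\varphi(\tilde x)|\ls r_j^{1-2n/p}\min(1,r_j^{-2}|x-\tilde x|)\|\varphi\|_p$. Summing over $j$, we get
\begin{equation}\label{hol}
\|P\varphi\|_{C^{1/2-n/p}}\ls\|\varphi\|_p,\qquad2n<p\le\infty,\quad\deg\varphi=1 .
\end{equation}

\begin{lemma}\label{hom}
Let $\varphi$ be a $1$-form with $\varphi,\dbb\varphi\in L^1(M)$. Then
\begin{equation}\label{homP}
\varphi=\dbb P\varphi+P\dbb\varphi+S\varphi .
\end{equation}
If $\varphi$ and $\dbb\varphi$ are bounded, then $\E\varphi\wedge\E\varphi$ has trace $\varphi\wedge\varphi$.
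\end{lemma}

\begin{proof}
Since $P$ and $S$ are bounded on $L^1$, Friedrichs' lemma lets us assume that $\varphi$ and $\dbb\varphi$ are bounded. Then $f=\psi\E\varphi$ and $\db f=\psi\E\dbb\varphi+\db\psi\wedge\E\varphi$ are bounded in $|\cdot|_*$. By \eqref{homU}, $f=\db u+\beta$, where $u=Uf$ and $\beta=U\db f$. Both $u$ and $\beta$ are tangentially continuous and bounded in $|\cdot|_*$. Taking traces and using (T1), we get $\varphi=\dbb u+\beta$ on $M$, which is \eqref{homP}.

Next, $f\wedge f=\db(uf)-u\db f+\beta\wedge f$. By (T1) and (T2) its trace is
\[
\dbb(u\varphi)-u\dbb\varphi+\beta\wedge\varphi=(\dbb u+\beta)\wedge\varphi=\varphi\wedge\varphi.\qedhere
\]
\end{proof}

\section{The critical exponent}

The following lemma replaces \eqref{hol} when $p=2n$.

\begin{lemma}\label{crit}
For each $1$-form $\varphi\in L^{2n}(M)$ there is a continuous function $v$ with $\dbb(v-P\varphi)=0$ and $\|v\|_\infty\le C\|\varphi\|_{2n}$.
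\end{lemma}

\begin{proof}
We may assume that $\varphi$ is scalar. We may also assume that it is bounded, since it is a sum of bounded forms whose $L^{2n}$ norms add up to at most $2\|\varphi\|_{2n}$. Then $P\varphi$ is continuous. It is enough to bound its uniform distance from the functions holomorphic near $\overline D$. Let $\nu$ be a measure on $M$ of total variation $1$ which annihilates these functions, and put
\[
g_j(y)=\Bigl|\int k_j(x,y)\,d\nu(x)\Bigr|,\qquad q=\frac{2n}{2n-1}.
\]
By the Hahn--Banach theorem and H\"older's inequality, it suffices to prove that $\|\sum g_j\|_q\ls1$.

For each $j$ cover $M$ by balls $B$ of radius $r_j$ whose centers are $r_j$-separated. Let $B'\subset B''$ be fixed concentric dilates of $B$ with the following properties. For $y\in B$ and $i\ge j$, the support of $k_i(\cdot,y)$ lies in $B'$. For $x\in B'$, the ball $B(x,r_j)$ lies in $B''$. For each $j$ the balls $B''$ have bounded overlap. Put $c_B=r_j^{2n-1}\sup_Bg_j$.

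We have $(\sum g_j)^q\le q\sum_jg_j(\sum_{i\ge j}g_i)^{q-1}$, and $\int_Bg_i\ls r_i|\nu|(B')$ for $i\ge j$. We apply Jensen's inequality on each $B$. The powers of $r_j$ cancel, because $(2n-1)(q-1)=1$, and we obtain
\begin{equation}\label{wolff}
\Bigl\|\sum g_j\Bigr\|_q^q\ls\sum_j\sum_Bc_B\,|\nu|(B')^{q-1}.
\end{equation}

With $d=d(x,\xi)$, define
\[
m_j(x)=\int\min\Bigl(1,\frac{r_j}d\Bigr)d|\nu|(\xi),\qquad
e_j(x)=\int\min\Bigl(\frac d{r_j},\frac{r_j}d\Bigr)d|\nu|(\xi).
\]
On $B''$ the values of $m_j$ are comparable to each other, and $|\nu|(B'')\ls m_j$. Clearly $c_B\ls|\nu|(B')$. We claim that also
\begin{equation}\label{cancel}
c_B\ls e_j(x)\quad\text{for all }x\in B'' .
\end{equation}
Indeed, by convexity the peak function
\[
H(\xi)=\bigl(1+r_j^{-2}\rho_x\cdot(x-\xi)\bigr)^{-1}
\]
is holomorphic near $\overline D$. On $M$ it satisfies $|H-1|\ls d^2/r_j^2$ and $|H|\ls r_j^2/d^2$. Let $y\in B$ and $k=r_j^{2n-1}k_j(\cdot,y)$. This function is bounded and vanishes for $d\ge Cr_j$. With \eqref{lip} we get
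\[
|k(\xi)-k(x)H(\xi)|\ls\min(d/r_j,\,r_j/d).
\]
Since $\int H\,d\nu=0$, \eqref{cancel} follows.

Next we show that
\begin{equation}\label{ball}
c_B\,|\nu|(B')^{q-1}\ls\int_{B''}e_j\,m_j^{q-2}\,d|\nu| .
\end{equation}
If $e_j\ge m_j/2$ throughout $B'$, this holds because the left side is $\ls|\nu|(B')^q\ls\int_{B'}m_j^{q-1}d|\nu|$. Otherwise $e_j(x)<m_j(x)/2$ for some $x\in B'$. As $m_j(x)\le|\nu|(B(x,r_j))+e_j(x)$, we then have $|\nu|(B'')\approx m_j$ on $B''$. In this case \eqref{ball} follows from \eqref{cancel}.

Finally, fix $x$. The numbers $m_i=m_i(x)\in(0,1]$ decrease, and
\[
m_i-m_{i+1}\ge\frac12\int_{d\ge r_i}\frac{r_i}d\,d|\nu| .
\]
Splitting the set $0<d<r_j$ into dyadic shells, we get $e_j\ls\sum_{i\ge j}2^{j-i}(m_i-m_{i+1})$. Since $1<q<2$, we have $m_j^{q-2}\le m_i^{q-2}$ for $i\ge j$. Hence
\[
\sum_je_j\,m_j^{q-2}\ls\sum_i(m_i-m_{i+1})\,m_i^{q-2}\le\int_0^1t^{q-2}\,dt<\infty .
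\]
By \eqref{ball} and the bounded overlap, the right side of \eqref{wolff} is bounded by a constant.
\end{proof}

\section{Reduction to a bounded connection form}

\begin{lemma}\label{gauge}
Let $\omega\in L^p$ be integrable near $0$, where $2n\le p<\infty$. There is a continuous invertible $G$, with $\dbb G\in L^{2n}$, such that the following hold. If $p=2n$, then $\omega^G\in L^{4n}$ near $0$. If $p>2n$, then $G\in C^{1/2-n/p}$ and $\omega^G$ is bounded near $0$.
\end{lemma}

\begin{proof}
Multiply $\omega$ by a cutoff function equal to $1$ near $0$. Then $\omega$ is defined on all of $M$, and $\|\omega\|_p$ is as small as we wish. The curvature $F=\dbb\omega-\omega\wedge\omega$ is in $L^n$ and vanishes near $0$.

Starting from $v_0=I$, we choose continuous matrices with
\[
\dbb\bigl(v_{k+1}+P(v_k\omega)\bigr)=0,\qquad\|v_{k+1}\|_\infty\le C\|\omega\|_p\|v_k\|_\infty .
\]
For $p=2n$ we use Lemma \ref{crit}. For $p>2n$ we take $v_{k+1}=-P(v_k\omega)$, and \eqref{hol} gives the same bound for its $C^{1/2-n/p}$ norm. Thus $G=\sum v_k$ is close to $I$ and has the stated continuity. Inductively, \eqref{homP} gives
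\[
\dbb v_{k+1}=-v_k\omega+P(\dbb v_k\wedge\omega+v_k\dbb\omega)+S(v_k\omega).
\]
By \eqref{PJ}, $P$ maps $L^n$ to $L^{2n}$. Therefore
\[
\|\dbb v_{k+1}\|_{2n}\le C\|\omega\|_{2n}\|\dbb v_k\|_{2n}+C_\omega\|v_k\|_\infty ,
\]
and $\sum\dbb v_k$ converges in $L^{2n}$. Summing over $k$, we find that $\eta=\dbb G+G\omega\in L^{2n}$ satisfies
\begin{equation}\label{eta}
\eta=P(\eta\wedge\omega+GF)+S(G\omega).
\end{equation}

Let $\chi_1\ge0$ be a smooth cutoff function, equal to $1$ near $0$, whose support is disjoint from that of $F$. Put $u=\chi_1|\eta|$. Since $|\chi_1(x)-\chi_1(y)|\ls d(x,y)$, \eqref{eta} and \eqref{PJ} give
\[
u\le Lu+g,\qquad Lu=CJ_1(|\omega|u),\qquad g=C_\omega\bigl(1+J_2(|\omega||\eta|)\bigr).
\]
Put $p^*=4n$ if $p=2n$, and $p^*=\infty$ if $p>2n$. By H\"older's inequality and the mapping properties of $J_k$, we have $g\in L^{p^*}$. For the same reason the positive operator $L$ has norm at most $C\|\omega\|_p<1/2$ on both $L^{2n}$ and $L^{p^*}$. Iterating the inequality, we get $u\le\sum L^kg\in L^{p^*}$. As $\omega^G=\eta G^{-1}$, the lemma follows.
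\end{proof}

\section{Extension to the concave side}

We first extend $\omega$ with a controlled curvature, and then remove the curvature. When $s=\infty$, an estimate involving $s$ is asserted for every finite $s$.

\begin{lemma}\label{approx}
Let $\omega$ be bounded and integrable near $0$. On $\Omega$, near $0$, there is a continuous $1$-form $\alpha$ with trace $\omega$, such that $F=\db\alpha-\alpha\wedge\alpha$ has trace zero and
\begin{equation}\label{alpha}
|\alpha|_*\ls1,\qquad|F|_*\ls\rho^{\kappa-1/2}
\end{equation}
for some $0<\kappa\le1/2$. If $\omega\in C^s$, $0<s\le l$, we may take $\alpha$ of class $C^s$ in a full neighborhood of $0$, with $|F|\ls\rho^{s-1}$ on $\Omega$.
\end{lemma}

\begin{proof}
For the first assertion, cut off $\omega$ and take $\alpha=\E\omega$ and $\kappa=1/2$. Then \eqref{E}, (T1) and Lemma \ref{hom} apply.

For the second we use the $C^l$ coordinates $(x,t)$, where $x=(z',x_n)$ and $t=\rho$.

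Suppose that $s<1$. Write $\omega=\sum_{j<n}\omega_jd\bar z_j$, and put $\alpha=\sum_{j<n}(\omega_j*\phi_{|t|})(x)\,d\bar z_j$, where $\phi_t$ is a mollifier at scale $t$. Then $\alpha\in C^s$ and $|\nabla\alpha|\ls t^{s-1}$ for $t>0$, so $|F|\ls t^{s-1}$. The fields $X_{\bar j}$ are tangent to the level sets of $t$ and have $C^1$ coefficients. Freezing these at $t=0$ changes $X_{\bar j}\alpha_k$ by $O(t^s)$. For a $C^1$ field $X=\sum c_i(x)\partial_i$ and $u\in C^s$, the commutator $X(u*\phi_t)-(Xu)*\phi_t$ equals
\[
\int\bigl(u(y)-u(x)\bigr)\sum_i\partial_{y_i}\bigl[(c_i(y)-c_i(x))\phi_t(x-y)\bigr]dy=O(t^s).
\]
So \eqref{int} gives $X_{\bar j}\alpha_k-X_{\bar k}\alpha_j=[\alpha_j,\alpha_k]+O(t^s)$, that is, $|\db\rho\wedge F|\ls t^s$. Hence $F$ has trace zero, and \eqref{alpha} holds with $\kappa=\min(s,1/2)$.

Suppose that $s\ge1$. Start with any $C^s$ extension $\alpha$, so that $F\in C^{s-1}$. Assume that the derivatives of $F$ of order less than $k$ vanish on $M$, where $k$ is an integer with $0\le k\le s-1$. Then $F=t^kg(x)+o(t^k)$ with $g\in C^{s-1-k}$. We have $\db\rho\wedge g=0$ on $M$. For $k=0$ this is \eqref{int}. For $k\ge1$ it follows by comparing the terms of order $t^{k-1}$ in the Bianchi identity
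\begin{equation}\label{bianchi}
\db F=\alpha\wedge F-F\wedge\alpha .
\end{equation}
So $g=\db\rho\wedge g_1$ on $M$, with $g_1\in C^{s-1-k}$. By Whitney's extension theorem there is $\beta\in C^s$ with $\partial_t^i\beta=0$ for $i\le k$ and $\partial_t^{k+1}\beta=k!\,g_1$ on $M$. The curvature of $\alpha-\beta$ is $o(t^k)$. After the last step, $k=[s]-1$, we have $F=0$ on $M$ and $|F|\ls t^{s-1}$. We take $\kappa=1/2$. For $s=\infty$ we sum the corrections by Borel's lemma.
\end{proof}

\begin{lemma}\label{ext}
Let $\alpha$ be as in Lemma \ref{approx}. On $\Omega$, near $0$, there is a continuous $b$ with $|b|_*\ls\rho^\kappa$, such that $\theta=\alpha+b$ is integrable and has trace $\omega$. In the $C^s$ case we also have
\begin{equation}\label{b}
|b|\ls\rho^{s-1/2},\qquad|\db b|\ls\rho^{s-1}.
\end{equation}
\end{lemma}

\begin{proof}
Use the operator $T$ for a function $\chi$ which is $1$ near $0$ and is supported in the neighborhood where \eqref{alpha} holds. Consider the Banach space of $1$-forms on $V$ with finite norm
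\[
\|b\|=\sup\rho^{-\kappa}|b|_*+\sup\rho^{1/2-\kappa}|\db b|_* .
\]
The curvature of $\alpha+b$ is $\db b+f(b)$, where
\[
f(b)=F-\alpha\wedge b-b\wedge\alpha-b\wedge b .
\]
By \eqref{prod}, \eqref{alpha} and \eqref{bianchi}, $f(b)$ and $\db f(b)$ are $O(\rho^{\kappa-1/2})$ in $|\cdot|_*$. In particular they are in $L^1$. Since $|f(b)-F|_*=O(\rho^\kappa)$, the trace of $f(b)$ is zero. So extension by zero commutes with $\db$, and Lemma \ref{T} shows that $\mathcal N(b)=-Tf(b)$ satisfies
\begin{equation}\label{dN}
\db\mathcal N(b)=-f(b)+T\db f(b).
\end{equation}
Thus $\|\mathcal N(0)\|\le C_1$, with $C_1$ independent of $\epsilon$. If $\|b\|,\|b'\|\le2C_1$, then $g=f(b)-f(b')$ satisfies
\[
|g|_*\ls\rho^\kappa\|b-b'\|,\qquad|\db g|_*\ls\rho^{\kappa-1/2}\|b-b'\| .
\]
As $\rho<\epsilon$, Lemma \ref{T}(i) and \eqref{dN} give $\|\mathcal N(b)-\mathcal N(b')\|\le C\epsilon^{1/2}\|b-b'\|$. For small $\epsilon$ there is therefore a fixed point $b$. It is continuous and has trace zero.

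By \eqref{dN}, the curvature of $\theta=\alpha+b$ is $R=T\db f(b)$. The Bianchi identity for $\theta$ gives $\db f(b)=\db R=\theta\wedge R-R\wedge\theta$. By Lemma \ref{T}(i), the finite number $\sup\rho^{1/2-\kappa}|R|_*$ is at most $C\epsilon^{1/2}$ times itself. Hence $R=0$ for small $\epsilon$.

In the $C^s$ case $\alpha$ is bounded, so \eqref{prod} gives $|f(b)|\ls\rho^{s-1}+|b|$. By Lemma \ref{T}(ii), a bound $|b|\ls\rho^\gamma$ on compact subsets of $\Sigma$, with $\gamma>-1$, improves to $|b|\ls\rho^{\min(s-1,\gamma)+1/2}$. Starting from $\gamma=-1/2$, we reach the first bound in \eqref{b} in finitely many steps. The second follows from $\db b=-f(b)$.
\end{proof}

\section{The frame and its H\"older continuity}

We begin with the interior problem.

\begin{lemma}\label{interior}
Let $X\subset\C^n$ be bounded and pseudoconvex, and let $X'\Subset X$. If $\theta$ is integrable on $X$ and $\|\theta\|_\infty$ is small, there is a frame $A$ on $X'$ with $|A-I|\le C\|\theta\|_\infty$.
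\end{lemma}

\begin{proof}
Let $H$ be the orthogonal projection onto the $\db$-closed forms, followed by the minimal solution operator. It is bounded on $L^2(X)$ by H\"ormander's theorem \cite[Ch.~4]{Ho}. It satisfies $f=\db Hf+H\db f$ for $1$-forms with $f,\db f\in L^2$. The Neumann series solves $A=I-H(A\theta)$, with $\|A-I\|_2+\|\db A\|_2\ls\|\theta\|_\infty$. Then $\eta=\db A+A\theta$ satisfies $\eta=H(\eta\wedge\theta)$, so $\eta=0$. Thus $|\db(A-I)|\ls\|\theta\|_\infty(1+|A-I|)$. Interior $L^p$ estimates and Sobolev's inequality, applied finitely often, give continuity and the stated bound.
\end{proof}

By dilation, a locally bounded integrable $\theta$ has local frames. The quotient $A_1A_2^{-1}$ of two frames is holomorphic. So $\theta$ defines a holomorphic vector bundle. The rows of a frame are holomorphic sections of this bundle, and the columns of its inverse are holomorphic sections of the dual.

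\begin{lemma}\label{concave}
Let $\theta$ be continuous and integrable on $\Omega$ near $0$, with $|\theta|_*\ls1$. Then $\theta$ has a frame $A$ on $\Omega$ near $0$, such that $A$ and $A^{-1}$ are of class $C^{1/2}$ up to $M$.
\end{lemma}

\begin{proof}
Pull back by the dilation $(z',z_n)\mapsto(tz',t^2z_n)$, with $t$ small. Then $t^{-2}\rho$ becomes a strictly convex function $\rho^t$, which tends to $|z'|^2-y_n$ as $t\to0$. Since $\theta=O(1)+O(\rho^{-1/2})\db\rho$, the pullback of $\theta$ is $O(t)$ on compact subsets of $\Omega_0=\{y_n<|z'|^2\}$.

\emph{Step 1. A frame on a Hartogs figure.} Write $z'=(z_1,z'')$. The variable $z''$ is present because $n\ge3$. Put
\[
\Delta=\{|z_1|<4\},\qquad R=\{2<|z_1|<4\},\qquad\Pi=\{|z''|<4,\ |z_n|<1\},
\]
\[
\Pi'=\{(z'',z_n)\in\Pi:\ |z''|>2\ \text{ or }\ y_n<-1/2\}.
\]
The set $Y=(R\times\Pi)\cup(\Delta\times\Pi')$ is relatively compact in $\Omega_0$. Cover $\overline{\Pi'}$ by finitely many balls $O$ with $\Delta\times O\Subset\Omega_0$. Lemma \ref{interior} gives frames $A_R$ on $R\times\Pi$ and $A_O$ on $\Delta\times O$, all within $Ct$ of $I$.

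For parameters $(z'',z_n)\in O\cap\Pi'$, we have the Birkhoff factorization
\[
A_RA_O^{-1}=g_-^{-1}g_+ .
\]
Here $g_+^{\pm1}$ are holomorphic for $|z_1|<4$, $g_-^{\pm1}$ are holomorphic for $2<|z_1|\le\infty$, and $g_-=I$ at $z_1=\infty$. The factors exist, and depend holomorphically on the parameters, by the Laurent splitting and the inverse function theorem in $H^\infty(R)$. They are unique by Liouville's theorem. Changing $O$ multiplies the left side on the right by a matrix which is holomorphic and invertible for $z_1\in\Delta$. Hence $g_-$ and $g_+A_O$ do not depend on $O$.

By Hartogs' theorem, $g_-$ and $g_-^{-1}$ extend from $R\times\Pi'$ to $R\times\Pi$. So $g_-A_R$ and the matrices $g_+A_O$ together define a frame $A$ on $Y$.

\emph{Step 2. Extension of the frame.} Fix $c$ with $|c|<1$. The slice $z_n=c$ has dimension at least $2$, and for small $t$ its level set $\{\rho^t=10\}$ lies in $Y$. In this slice, holomorphic sections given just outside a level set of $\rho^t$ in $\Omega$ extend across it. Indeed they do so in local frames, by the Hartogs--Levi theorem, and the local extensions agree by the identity theorem. The same holds if the level set is a single point. The level sets are compact, so the extension continues down through all positive levels. Thus $A$ and $A^{-1}$ extend, slice by slice, to the connected set
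\[
Z=\{0<\rho^t<10,\ |z_n|<1\}.
\]
The set of points of $Z$ near which the extended sections are jointly holomorphic is open and nonempty. It is closed in $Z$ by Hartogs' lemma on separate analyticity \cite[Lemma 2.2.11]{Ho}. So $A$ is a frame on $Z$. Undoing the dilation, we have a frame on $\Omega$ near $0$.

\emph{Step 3. Estimates.} Let $z\in\Omega$ be near $0$, and let $v$ be a unit vector with $\rho_z\cdot v=0$. Consider the disc $z+\xi v$, $|\xi|\le\delta$, with $\delta$ small and fixed. On it $\rho\ge\rho(z)+|\xi|^2/2$. So the closed disc lies in $\Omega$, and its boundary lies in a compact subset of the domain of $A$ which is independent of $z$. On the disc we have $|\db\rho(\bar v)|\ls|\xi|\ls\rho^{1/2}$, and hence $|\theta(\bar v)|\ls|\theta|_*\ls1$. The restriction $u(\xi)$ of $A$, or of $A^{-1}$, therefore satisfies $|\partial u/\partial\bar\xi|\le C|u|$. Subtract the Cauchy transform of $\partial u/\partial\bar\xi$ and apply the maximum principle. This gives
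\[
\sup|u|\le\sup_{|\xi|=\delta}|u|+C'\delta\sup|u| .
\]
Taking $C'\delta\le1/2$, we see that $A$ and $A^{-1}$ are bounded near $0$.

Let $\chi_1$ be a cutoff function with small support, equal to $1$ near $0$. Then $|\db(\chi_1A)|_*\ls1$. By \eqref{homU} and Lemma \ref{Ulem}, $\chi_1A=U\db(\chi_1A)$ is of class $C^{1/2}$ up to $M$. Since $A^{-1}$ is bounded, it has the same regularity near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (a) and (b)]
If $\omega$ is bounded, apply Lemmas \ref{ext} and \ref{concave}. By (T2), the trace of $\db A=-A\theta$ is $-A\omega$. By (T1), $A|_M$ satisfies \eqref{frame}, and it is of class $C^{1/2}$.

If $A$ is a frame for $\omega^G$, then $AG$ is a frame for $\omega$. So Lemma \ref{gauge} reduces the case $2n<p<\infty$ to the bounded case, and it reduces the case $p=2n$ to the case $p=4n$.
\end{proof}

\section{Higher order derivatives}

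For real $t$ let $\Lambda^t=B^t_{\infty,\infty}(\C^n)$. We use three standard facts \cite{Tr}.

First, $\cB$ is pseudolocal, and it maps compactly supported elements of $\Lambda^t$ into $\Lambda^{t+1}_{\rm loc}$.

Second, if $t_0<t<t_1$ and $\|u_j\|_{\Lambda^{t_i}}\ls r_j^{t-t_i}$ for $i=0,1$, then $\sum u_j\in\Lambda^t$.

Third, membership of $g$ in $\Lambda^t$ is characterized locally by $|g*\phi_\delta|\ls\delta^t$. Here $\phi$ is a high power of the Laplacian applied to a bump function in the unit ball, and $\phi_\delta=\delta^{-2n}\phi(\cdot/\delta)$. This has the following consequence.
\begin{itemize}
\item[(Z)] Let $g=0$ on $D$ and $|g|\ls\rho^t$ on $\Omega$, where $t>-1$. Suppose either that $g$ agrees on $\Omega$ with an element of $\Lambda^t$, or that $|\nabla^kg|\ls\rho^{t-k}$ on $\Omega$ for all $k$. Then $g\in\Lambda^t$ locally.
\end{itemize}
To see this, estimate $g*\phi_\delta$ by the size of $g$ at points within $2\delta$ of $M$, and by the other hypothesis at the remaining points of $\Omega$.

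We work near a point $x_0\in M$ close to $0$. For $t>0$, let $W^t$ be the class of functions on $\Omega$ which have, near $x_0$, a decomposition
\[
u=\tilde u+u',\qquad\tilde u\in\Lambda^t,\quad|u'|\ls\rho^t,\quad|\db u'|\ls\rho^{t-1}.
\]
The next lemma uses only the $C^2$ regularity of $M$.

\begin{lemma}\label{reg}
Let $\gamma>0$, and let $u$ be continuous on $\overline\Omega$ near $x_0$. Suppose that $\db u=f+e$ on $\Omega$, where $f\in\Lambda^\gamma$, $e$ has trace zero, and
\[
|e|\ls\rho^{\gamma-1/2},\qquad|\db e|\ls\rho^{\gamma-1}.
\]
Then $u\in W^{\gamma+1/2}$.
\end{lemma}

\begin{proof}
Multiply $e$ by a cutoff function equal to $1$ near $x_0$, and extend it by zero. The estimates persist, and $\db e$ has no mass on $M$.

We first show that $\cB e\in W^{\gamma+1/2}$. Write $e=\sum e_j$ by a dyadic partition of unity in $\rho$, with $\rho\approx r_j$ on the support of $e_j$. Then $|e_j|\ls r_j^{\gamma-1/2}$ and $|\db e_j|\ls r_j^{\gamma-3/2}$. Let $\tilde e_j$ be the convolution of $e_j$ with a radial mollifier of radius $cr_j$, with $c$ small. By (Z), $\tilde e=\sum\tilde e_j\in\Lambda^{\gamma-1/2}$, so $\cB\tilde e\in\Lambda^{\gamma+1/2}_{\rm loc}$. The kernel of $\cB$ is harmonic off the origin. By the mean value property, $\cB(e_j-\tilde e_j)$ is the convolution of $e_j$ with a kernel supported in the ball of radius $cr_j$, whose $L^1$ norm is $O(r_j)$. It is therefore supported where $\rho\approx r_j$, and it is $O(r_j^{\gamma+1/2})$. In the same way
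\[
\db\cB(e_j-\tilde e_j)=e_j-\tilde e_j-\cB(\db e_j-\db\tilde e_j)=O(r_j^{\gamma-1/2}).
\]
This proves the assertion. In particular $v=u-\cB e$ is continuous on $\overline\Omega$ near $x_0$.

Near $x_0$ we have $\db e=-\db f$ on $\Omega$. So $\db e\in\Lambda^{\gamma-1}$ near $x_0$, by (Z). Hence $\db v=f+\cB\db e$ agrees on $\Omega$, near $x_0$, with a form of class $\Lambda^\gamma$. It remains to show that $v$ agrees there with an element of $\Lambda^{\gamma+1/2}$.

Choose $\phi\in C_0^\infty$ supported near $(0,\dots,0,i)$, with integral $1$ and with vanishing moments of orders $1,\dots,[\gamma]+1$. Put $\phi_j=r_j^{-2n}\phi(\cdot/r_j)$. By \eqref{rho}, for large $j$, convolution with $\phi_j$ at points of $\overline\Omega$ near $x_0$ uses only values in $\Omega$. Put $v_j=v*(\phi_{j+1}-\phi_j)$. Then $|\db v_j|\ls r_j^\gamma$ on $\overline\Omega$ near $x_0$. For a cutoff function $\chi_1$ equal to $1$ near $x_0$, \eqref{homU} gives
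\[
\chi_1v_j=U(\chi_1\db v_j)+U(v_j\db\chi_1).
\]
At points close to $x_0$, the cone meets the support of $\db\chi_1$ only in a fixed compact subset of $\Omega$. There $|v_j|\ls r_j^\gamma$, by interior regularity. So Lemma \ref{Ulem} gives $\|v_j\|_{C^{1/2}}\ls r_j^\gamma$ on a fixed neighborhood of $x_0$ in $\overline\Omega$.

Extend $v_j$ from this neighborhood to $\hat v_j\in C^{1/2}(\C^n)$, with comparable norm. Put $u_j=\hat v_j*(\phi_{j+1}+\phi_j)$. Then $\|u_j\|_{C^{k+1/2}}\ls r_j^{\gamma-k}$ for all integers $k\ge0$. Hence $\sum_{j\ge j_0}u_j\in\Lambda^{\gamma+1/2}$. On $\overline\Omega$ near $x_0$, for large $j_0$, this sum telescopes to $v-v*\phi_{j_0}*\phi_{j_0}$. The last term is smooth in a full neighborhood of $x_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (c)]
Take $\theta=\alpha+b$ as in the $C^s$ case of Lemma \ref{ext}, and let $A$ be its frame from Lemma \ref{concave}. As before, $A|_M$ is a frame for $\omega$, and $A\in W^{1/2}$.

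Suppose that $A=\tilde A+A'\in W^t$, and put $\gamma=\min(s,t)$. Then $\db A=f+e$, where
\[
f=-\tilde A\alpha\in\Lambda^\gamma,\qquad e=-A'\alpha-Ab,
\]
\[
\db e=-\db A'\wedge\alpha-A'\db\alpha+A\theta\wedge b-A\db b .
\]
We have $|\db\alpha|\ls1+\rho^{s-1}$, and $|\theta\wedge b|\ls|b|$ by \eqref{prod}. So \eqref{b} gives $|e|\ls\rho^{\gamma-1/2}$ and $|\db e|\ls\rho^{\gamma-1}$. The trace of $e$ is zero, since $|\db\rho\wedge e|\ls\rho^t+\rho^\kappa$. By Lemma \ref{reg}, $A\in W^{\gamma+1/2}$.

For finite $s$ we reach $A\in W^{s+1/2}$ in finitely many steps, and $A=\tilde A$ on $M$. For $s=\infty$ the same $A$ belongs to every $W^t$, at every point $x_0$ of a fixed neighborhood of $0$. Hence $A|_M$ is smooth there.
\end{proof}

\section{Scaling examples on the Heisenberg group}

We prove Theorem \ref{sharp}. On the Heisenberg group we use the coordinates $(z',x_n)$ and their Lebesgue measure. Then $z_n=x_n+i|z'|^2$ and $X_{\bar k}=\partial_{\bar k}-iz_k\partial_{x_n}$.

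Choose a real $\psi\in C_0^\infty(\C)$, not identically zero, supported in $1<y<2$. We require that $\int x^k\psi(x+iy)\,dx=0$ for $0\le k\le L$, where $L$ is large. The functions
\[
u_j=r_j^{-1}\bar z_1\,\psi(z_n/r_j^2),\qquad j\ge1,
\]
are non-isotropic dilates of a single test function, and their supports are disjoint. Thus
\begin{equation}\label{size}
\|\dbb u_j\|_p\ls r_j^{2n/p-1},\qquad\|\dbb u_j\|_{C^s}\ls r_j^{-1-2s}.
\end{equation}
We take $\omega=\sum c_j\dbb u_j$, for constants $c_j$ to be chosen, and we put
\[
\ell_j(v)=r_j^{-2n}\int v\,\bar u_j .
\]
The number $\ell_j(u_j)=C_0>0$ does not depend on $j$. If $v$ is continuous, then $\ell_j(v)\to0$. If $v\in\Lambda^t$, $0<t<L$, then integration in $x_n$ first gives $\ell_j(v)=O(r_j^{2t})$.

The CR vector field $X=z_1X_{\bar2}-z_2X_{\bar1}=z_1\partial_{\bar2}-z_2\partial_{\bar1}$ is divergence free, and it annihilates $x_n$ and $|z'|^2$. So $\bar u_j=X(r_j^{-1}\bar z_2\psi(z_n/r_j^2))$. Integrating by parts, we see that $\ell_j(v)$ depends only on $\dbb v$ near the support of $u_j$. If $A$ is a frame near $0$, then $v=\log A$ satisfies $\dbb v=-\omega$. Hence
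\[
\ell_j(v)=-C_0c_j\quad\text{for large }j .
\]
So a continuous frame requires $c_j\to0$, and a frame in $\Lambda^t$ requires $c_j=O(r_j^{2t})$. By \eqref{size}, the choices
\[
c_j=1,\qquad c_j=j^{-2}r_j^{1-2n/p},\qquad c_j=j^{-2}r_j^{1+2s}
\]
prove (a), (b) and (c), respectively. \qed

\begin{thebibliography}{99}

\bibitem{AH} A. Andreotti and C. D. Hill, E. E. Levi convexity and the Hans Lewy problem, Part I, Ann. Scuola Norm. Sup. Pisa 26 (1972) 325--363.

\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, Sobolev martingales, Rev. Mat. Iberoam. 37 (2021) 1225--1246.

\bibitem{BB} J. Bourgain and H. Brezis, New estimates for elliptic equations and Hodge type systems, J. Eur. Math. Soc. 9 (2007) 277--315.

\bibitem{CS} S.-C. Chen and M.-C. Shaw, Partial Differential Equations in Several Complex Variables, AMS/IP Studies in Adv. Math. 19 (2001).

\bibitem{G} X. Gong, Integrability of Koszul connections on complex vector bundles over domains in $\C^n$, arXiv:2512.10820.

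\bibitem{GW1} X. Gong and S. M. Webster, Regularity for the CR vector bundle problem I, Pure Appl. Math. Q. 6 (2010) 983--998.

\bibitem{GW2} X. Gong and S. M. Webster, Regularity for the CR vector bundle problem II, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011) 129--191.

\bibitem{He} G. M. Henkin, The Lewy equation and analysis on pseudoconvex manifolds, Russ. Math. Surv. 32 (1977) 59--130.

\bibitem{Ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland (1990).

\bibitem{MM} L. Ma and J. Michel, On the regularity of CR structures for almost CR vector bundles, Math. Z. 218 (1995) 135--142.

\bibitem{R} V. S. Rychkov, On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains, J. London Math. Soc. 60 (1999) 237--257.

\bibitem{Si} Y.-T. Siu, A Hartogs type extension theorem for coherent analytic sheaves, Ann. of Math. 93 (1971) 166--188.

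\bibitem{St} D. Stolyarov, Hardy--Littlewood--Sobolev inequality for $p=1$, Sb. Math. 213 (2022) 844--889.

\bibitem{Tr} H. Triebel, Theory of Function Spaces, and Theory of Function Spaces II, Birkh\"auser (1983, 1992).

\bibitem{U} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982) 31--42.

\bibitem{WY} Y. Wang and P.-L. Yung, A subelliptic Bourgain--Brezis inequality, J. Eur. Math. Soc. 16 (2014) 649--693.

\bibitem{W} S. M. Webster, The integrability problem for CR vector bundles, Proc. Symp. Pure Math. 52 (1991) part 3, 355--368.

\end{thebibliography}
\end{document}
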